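\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title{Critical Fluctuations for Dean--Kawasaki Models:\\ Convergence to the Stochastic Cahn--Hilliard Equation}
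\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ Langevin particles on the torus in one or two dimensions, with an interaction of Kac type, close to the critical point of condensation. Their empirical measure solves a Dean--Kawasaki equation, and equations of this kind are known to have no solutions other than empirical measures. We show that they nevertheless have a nonlinear continuum limit. If the range of the interaction is $N^{-1/4}$, the rescaled density converges to the solution of the stochastic Cahn--Hilliard equation with conservative space-time white noise, known in physics as Model~B. In two dimensions the limit is the Wick renormalised equation, and the renormalisation appears as a logarithmic shift of the critical temperature. The result holds out of equilibrium, on every finite time interval, and without regularisation of the noise. It is the counterpart, for particles in the continuum, of a conjecture of Giacomin, Lebowitz and Presutti on lattice gases.
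\end{abstract}

\section{Introduction}

Fluctuating hydrodynamics offers two stochastic partial differential equations (SPDEs) for a conserved density of diffusing particles. The Dean--Kawasaki equation~\cite{Dean,Kawasaki} is derived from the particles and has multiplicative noise. The stochastic Cahn--Hilliard equation~\cite{Cook}, which is Model~B of~\cite{HH}, is postulated on phenomenological grounds and has additive noise. It is the standard description of phase separation and of conservative critical dynamics. Dean~\cite{Dean} already stressed how different the two equations look.

Mathematically, the difference seems larger still. Konarovskyi, Lehmann and von Renesse~\cite{KLR1,KLR2} proved that the only solutions of the Dean--Kawasaki equation are empirical measures of particles. M\"uller, von Renesse and Zimmer~\cite{MRZ} showed that this rigidity persists for a wide class of models, including those of Vlasov--Fokker--Planck type. These equations are therefore exact, but their solutions are not continuum fields. One would like to know whether they contain a nonlinear continuum theory in some other sense. We prove that they do, and that at the critical point this theory is Model~B.

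Let $d\in\{1,2\}$ and $\T^d=\R^d/\Z^d$. For a probability density $J$ on $\R^d$ and $\eps>0$, put $\cJ f=\int J(z)f(\cdot-\eps z)\,\dd z$. Given an energy density $U$, define
\[
G(\mu)=\int_{\T^d}U(\cJ\mu)\,\dd x,\qquad \Phi_\mu=\frac{\delta G}{\delta\mu}=\cJ U'(\cJ\mu).
\]
At inverse temperature $\beta$, the particles obey
\begin{equation}\label{eq:particles}
\dd x^i_t=-\beta\nabla\Phi_{\mu_t}(x^i_t)\,\dd t+\sqrt2\,\dd W^i_t,\qquad \mu_t=\frac1N\sum_{i=1}^N\delta_{x^i_t},
\end{equation}
with independent Brownian motions $W^i$. The empirical measure solves the Dean--Kawasaki equation
\begin{equation}\label{eq:DK}
\partial_t\mu=\Delta\mu+\beta\nabla\cdot(\mu\nabla\Phi_\mu)+\sqrt{2/N}\,\nabla\cdot(\sqrt\mu\,\dot W).
\end{equation}
Suppose that density $1$ and $\beta=1$ is a critical point of the free energy $r\log r+\beta U(r)$. We take
\begin{equation}\label{eq:scaling}
\eps=N^{-1/4},\qquad \beta=1+\eps^2b_\eps,\qquad \phi^N_t=\frac{\mu_{t/\eps^2}-1}{\eps}.
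\end{equation}
Theorem~\ref{thm:main} states that, for a suitable choice of $b_\eps$, the field $\phi^N$ converges to the solution of
\begin{equation}\label{eq:CH}
\partial_t\bar\phi=\Delta\big(-\Delta\bar\phi+g\,\wick{\bar\phi^3}-b\bar\phi\big)+\sqrt2\,\nabla\cdot\dot B .
\end{equation}
Here $\dot B$ is vector-valued space-time white noise, $g>0$ is determined by $U$, and $b\in\R$ is arbitrary. For $d=2$ the solution is a distribution, the cube is a Wick power, and $b_\eps$ grows like $\frac{3g}{2\pi}\log\frac1\eps$. The particles may be started independently from any bounded profile $1+\eps\bar\phi_0$, so the result describes a quench into the critical region. It extends to second order Langevin particles of small mass (Corollary~\ref{cor:inertia}).

\subsection{Context and related work}

Away from criticality, the leading fluctuations of mean-field particle systems are Gaussian. See~\cite{HZZ} for a recent result in the kinetic setting. Regularised Dean--Kawasaki equations reproduce corrections to this behaviour~\cite{CF,DKP,DDP} and large deviations~\cite{FG}. At a critical point with an interaction of fixed range, Dawson~\cite{Dawson} found non-Gaussian fluctuations governed by a scalar stochastic differential equation. An SPDE can appear when the range shrinks.

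For dynamics \emph{without} a conservation law this is well understood. The Ising--Kac model with Glauber dynamics converges to the dynamical $\Phi^4_d$ model. This was shown in~\cite{BPRS,FR} for $d=1$, by Mourrat and Weber~\cite{MW} for $d=2$, and in~\cite{GMW} for $d=3$. Giacomin, Lebowitz and Presutti~\cite{GLP} conjectured that the conservative Kawasaki dynamics leads to the stochastic Cahn--Hilliard equation. Work towards the one-dimensional case can be found in~\cite{Iberti}. Wu~\cite{Wu} proved a one-dimensional version in which the particle system is replaced by a conservative SPDE with regularised noise. We are not aware of an earlier derivation of the two-dimensional equation~\eqref{eq:CH} from a particle system, or of a derivation from Langevin particles in any dimension. The equation itself was studied in~\cite{DPD96} for $d=1$ and in~\cite{RYZ} for $d=2$.

Several ingredients of our proof are borrowed. We split off the linear solution following Da Prato and Debussche~\cite{DPD03}, and use a stopping time as in~\cite{MW}. The interaction is written as the divergence of a stress, an idea of Irving and Kirkwood~\cite{IK}. Quadratic terms are averaged by means of correctors, as in the theory of amplitude equations~\cite{BHP}. The way in which microscopic nonlinearities survive only through constants is familiar from weak universality~\cite{HX}. What is new is the treatment of the conservative particle nonlinearity in Section~\ref{sec:averaging}, and its combination with an exact coupling of the particle noise to white noise in Section~\ref{sec:noise}.

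\section{Derivation of the equation for the critical fluctuations}
\label{sec:derivation}

In this section we rewrite~\eqref{eq:DK} in the variables~\eqref{eq:scaling}. No approximation is made. We write $\av{f,\varphi}$ for the pairing on $\T^d$ and $\hat f(k)=\av{f,e^{-ik\cdot x}}$ for $k\in2\pi\Z^d$, while $\hat J$ is the Fourier transform on $\R^d$. We drop the index $N$ and put
\[
\rho=1+\eps\phi,\qquad u=\cJ\phi .
\]
The drift in~\eqref{eq:particles} is a smooth function of the positions, so the system has a unique global solution. It\^o's formula and $N\eps^4=1$ give
\begin{equation}\label{eq:rescaled}
\dd\phi=\Big[\eps^{-2}\Delta\phi+\beta\eps^{-3}\nabla\cdot\big(\rho\,\nabla\cJ U'(1+\eps u)\big)\Big]\dd t+\nabla\cdot\dd Q .
\end{equation}
Here $Q$ is a vector-valued martingale measure with
\begin{equation}\label{eq:QV}
\dd[\av{Q,\zeta}]_t=2\av{\rho_t,|\zeta|^2}\,\dd t .
\end{equation}
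The next lemma extracts a second derivative from the interaction.

\begin{lemma}\label{lem:stress}
Let $V$ be smooth and $\tilde J(z)=-z\otimes\nabla J(z)$. Then $\nabla\cdot(\phi\,\nabla\cJ V'(u))=\nabla^2:\Theta_V$, where
\[
\Theta_V=-V(u)I+\int_0^1\!\!\int_{\R^d}\tilde J(z)\,V'\big(u(\cdot+\eps rz)\big)\,\phi\big(\cdot-\eps(1-r)z\big)\,\dd z\,\dd r .
\]
\end{lemma}

\begin{proof}
Testing the left-hand side with $\varphi$ gives $\av{V'(u),\nabla\cdot\cJ(\phi\nabla\varphi)}$. We insert
\[
\nabla\varphi(x-\eps z)=\nabla\varphi(x)-\eps\int_0^1\nabla^2\varphi(x-\eps rz)z\,\dd r
\]
and obtain
\[
\nabla\cdot\cJ(\phi\nabla\varphi)(x)=\nabla\varphi(x)\cdot\nabla u(x)+\int_0^1\!\!\int\tilde J(z):\nabla^2\varphi(x-\eps rz)\,\phi(x-\eps z)\,\dd z\,\dd r .
\]
Multiply by $V'(u(x))$ and integrate. An integration by parts in the first term and a shift of $x$ in the second give $\av{\Theta_V,\nabla^2\varphi}$.
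\end{proof}

Adding an affine function to $U$ does not change the dynamics, so we assume $U(1)=U'(1)=0$. Criticality means $U''(1)=-1$ and $U'''(1)=1$. With $g=(2+U''''(1))/6$, we define $V_4$ and $\tilde V_4$ by
\begin{align*}
\eps^{-1}U(1+\eps u)&=-\tfrac\eps2u^2+\tfrac{\eps^2}6u^3+\eps^3V_4(u),\\
U'(1+\eps u)&=-\eps u+\tfrac{\eps^2}2u^2+(g-\tfrac13)\eps^3u^3+\eps^4\tilde V_4(u).
\end{align*}
Let $\cA=\eps^{-2}\Delta(1-\cJ^2)$. By Lemma~\ref{lem:stress}, Equation~\eqref{eq:rescaled} becomes
\begin{gather}
\dd\phi=\cA\phi\,\dd t+\nabla^2:\Sigma\,\dd t+\nabla\cdot\dd Q,\label{eq:exact}\\
\Sigma=\eps^{-1}S_2+S_3+\cJ(gu^3-b_\eps u)I+\eps\Sigma_4,\label{eq:Sigma}
\end{gather}
where
\begin{gather*}
S_2=\tfrac12\cJ(u^2)I-\Theta_{u^2/2},\qquad S_3=\Theta_{u^3/6}-\tfrac13\cJ(u^3)I,\\
\Sigma_4=\beta\big(\cJ\tilde V_4(u)I+\Theta_{V_4}\big)+b_\eps\big(S_2+\eps S_3+\eps g\cJ(u^3)I\big).
\end{gather*}

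The terms $S_2$ and $S_3$ have a cancellation, which is best seen in Fourier variables. For a function $m$ of $\xi=(\xi_1,\dots,\xi_n)\in(\R^d)^n$, called a \emph{symbol}, we write
\[
m[f_1,\dots,f_n](x)=\sum_{k_1,\dots,k_n}m(\eps k_1,\dots,\eps k_n)\prod_{j=1}^n\hat f_j(k_j)e^{ik_j\cdot x}.
\]
Let $J$ be a radial Schwartz function. The symbol of $\Theta_{u^n/n}$ is
\[
\hat J(\xi_1)\cdots\hat J(\xi_{n-1})\Big(-\frac1n\hat J(\xi_n)I+\int_0^1\hat{\tilde J}\big((1-r)\xi_n-r(\xi_1+\dots+\xi_{n-1})\big)\dd r\Big).
\]
It is even, and it equals $(1-\frac1n)I$ at the origin because $\int\tilde J=I$. Hence the symbols of $S_2$ and $S_3$ are even and vanish at the origin. After symmetrisation and a Taylor expansion of the factor multiplying $\hat J(\xi_1)\cdots\hat J(\xi_{n-1})$, we obtain for $n=2,3$
\begin{equation}\label{eq:null}
S_n=s_n[\phi,\dots,\phi],\qquad s_n=\sum q\,r_q\quad\text{(finite sum)}.
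\end{equation}
Each $q$ is a homogeneous quadratic polynomial. Each $r_q$ is smooth, and all its derivatives are bounded and decay rapidly in all but one of the variables $\xi_1,\dots,\xi_n$. The symbol $s_n$ is symmetric, depends only on $J$, and satisfies $s_n(O\xi_1,\dots,O\xi_n)=Os_n(\xi)O^T$ for orthogonal matrices $O$.

\subsection{Additional comments and relation to other models}

On a fixed smooth field, $\eps^{-1}S_2$ and $S_3$ tend to zero by~\eqref{eq:null}, and $\cA$ tends to a multiple of $-\Delta^2$. This suggests~\eqref{eq:CH}. However, $\phi$ is not smooth. For $d=2$ the field $u$ oscillates by an amount of order one on the scale $\eps$, so $\eps^{-1}S_2$ is of order $\eps^{-1}$ and $S_3$ is of order one. We shall see that these two terms together act, in the limit, as a constant multiple of $\phi I$. The constant also receives a contribution from the dependence of~\eqref{eq:QV} on $\rho$. Thus the multiplicative Dean--Kawasaki noise leaves a trace in the critical temperature, although the noise in the limit is additive.

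Equation~\eqref{eq:exact} is closed in $\phi$. For a lattice gas the current is a function of the local configuration, and it has to be replaced by a function of the density through a local equilibrium argument. No such step is needed here, and we use no property of the Gibbs measure. For this reason the assumptions on $U$ concern only the critical density. For the same reason our argument does not settle the lattice conjecture of~\cite{GLP}. The case $d=3$ is not covered either.

\section{Main result: Convergence of Dean--Kawasaki dynamics to Model B}

We denote by $\C^s$ the closure of the smooth functions in the Besov space $B^s_{\infty,\infty}(\T^d)$. For standard facts on these spaces we refer to~\cite{BCD}. To measure distributions on the scale of the interaction, we use
\[
\|f\|_\eps=\|f(\eps\,\cdot)\|_{B^{-4}_{\infty,\infty}(\R^d)} .
\]
This norm is finite for empirical measures. It acts as the supremum norm on frequencies below $1/\eps$.

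\begin{assumption}\label{ass}
\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} $J$ is a radial Schwartz probability density, normalised by $\int|z|^2J(z)\,\dd z=d$.
\item\label{A2} $U\in C^\infty([0,\infty))$ satisfies $U''(1)=-1$, $U'''(1)=1$ and $g:=(2+U''''(1))/6>0$.
\item\label{A3} The initial positions are independent of the Brownian motions, and there is a deterministic distribution $\bar\phi_0$ such that, for every $\delta>0$,
\[
\|\cJ\phi^N_0-\bar\phi_0\|_{\C^{-\delta}}+\eps^\delta\|\phi^N_0\|_\eps\to0\quad\text{in probability}.
\]
\end{enumerate}
\end{assumption}

Condition~\ref{A2} says that the second and third derivatives of $r\log r+U(r)$ vanish at $r=1$ and that the fourth is positive. Condition~\ref{A3} implies that $\bar\phi_0$ has mean zero and belongs to every $\C^{-\delta}$.

Let $B$ be a two-sided cylindrical Wiener process on $L^2(\T^d;\R^d)$, and let
\[
X_t=\sqrt2\int_{-\infty}^te^{-(t-s)\Delta^2}\nabla\cdot\dd B_s .
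\]
We write $X^{:j:}$ for the Wick powers of this stationary Gaussian field. They are almost surely continuous in time with values in every $\C^{-\delta}$, see Lemma~\ref{lem:wick}. Fix $\alpha\in(0,1/30)$.

\begin{definition}\label{def:sol}
A process $\bar\phi=X+\psi$ is a \emph{solution} of~\eqref{eq:CH} on $[0,T]$ if $\psi\in C([0,T];\C^{-\alpha})$, $\sup_{t\le T}t^{2\alpha}\|\psi_t\|_{\C^{2\alpha}}<\infty$, and
\begin{equation}\label{eq:mildlimit}
\psi_t=e^{-t\Delta^2}(\bar\phi_0-X_0)+\int_0^t\Delta e^{-(t-s)\Delta^2}\mathsf F_s(\psi_s)\,\dd s,
\end{equation}
where $\mathsf F(\psi)=g\big(\psi^3+3\psi^2X+3\psi X^{:2:}+X^{:3:}\big)-b(\psi+X)$.
\end{definition}

Proposition~\ref{prop:global} shows that there is a unique solution for every $T$, and that it does not depend on $\alpha$. The renormalisation constant of the particle system is
\[
c_\eps=\sum_{k\in2\pi\Z^d\setminus\{0\}}\frac{\eps^2\hat J(\eps k)^2}{1-\hat J(\eps k)^2}.
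\]
It tends to $\frac1{12}$ for $d=1$ and equals $\frac1{2\pi}\log\frac1\eps+O(1)$ for $d=2$.

\begin{theorem}\label{thm:main}
Let $d\in\{1,2\}$ and let Assumption~\ref{ass} hold. There is a constant $\theta$, which depends only on $J$ and vanishes for $d=1$, such that the following is true. Let $b\in\R$, $T>0$ and
\[
\eps=N^{-1/4},\qquad\beta=1+\eps^2(3g\,c_\eps+\theta+b).
\]
Then, on an extension of the probability space of~\eqref{eq:particles}, there are cylindrical Wiener processes $B^N$ such that the solutions $\bar\phi^N$ of~\eqref{eq:CH} driven by $B^N$ and started from $\bar\phi_0$ satisfy, for every $\delta>0$,
\[
\sup_{t\le T}\Big(\|\cJ\phi^N_t-\bar\phi^N_t\|_{\C^{-\delta}}+\|\phi^N_t-\bar\phi^N_t\|_{\C^{-4}}\Big)\to0\quad\text{in probability}.
\]
In particular, $\phi^N$ converges in law in $C([0,T];\C^{-4})$ to the solution of the stochastic Cahn--Hilliard equation~\eqref{eq:CH}.
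\end{theorem}

The constant $\theta$ is given by the convergent integral~\eqref{eq:theta}. The limit depends on $U$ only through $g$, and not at all on $J$. For $d=1$ we have $\wick{\bar\phi^3}=\bar\phi^3-\frac14\bar\phi$, so~\eqref{eq:CH} is the classical function-valued equation.

\section{Examples}

\subsection{Liquid--vapour models}

Lebowitz, Mazel and Presutti~\cite{LMP} proved a phase transition in the continuum for a Kac energy with two-body attraction and four-body repulsion. With the critical density and temperature scaled to one, their energy density is, up to an affine function,
\[
U(r)=-\tfrac34r^2+\tfrac1{24}r^4 .
\]
It satisfies~\ref{A2} with $g=\frac12$. A second example is the Kac version of the penetrable sphere model of Widom and Rowlinson~\cite{WR}. Here $U(r)=-e^{1-r}$ and $g=\frac16$.

\subsection{Quench from independent particles}

Let $\bar\phi_0$ be bounded with mean zero, and let the initial positions be independent with density $1+\eps\bar\phi_0$. Write $\Delta_\lambda$ for the Littlewood--Paley block at the dyadic frequency $\lambda$. Rosenthal's inequality gives, for $2\le p<\infty$,
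\[
\big(\E\|\Delta_\lambda(\phi^N_0-\bar\phi_0)\|_p^p\big)^{1/p}\le C_p\big(\eps\lambda^{d/2}+\eps^3\lambda^d\big).
\]
Since $\|\Delta_\lambda f\|_\infty\le C\lambda^{d/p}\|\Delta_\lambda f\|_p$, condition~\ref{A3} follows by taking $p$ large. So although~\eqref{eq:DK} cannot be started from a smooth profile, particles sampled from that profile follow~\eqref{eq:CH} started from $\bar\phi_0$. The choice $\bar\phi_0=0$ is a quench from infinite temperature.

\subsection{Inertial Langevin dynamics}

Consider particles of mass $\mathfrak m$ with
\begin{equation}\label{eq:inertia}
\dd x^i_t=v^i_t\,\dd t,\qquad\mathfrak m\,\dd v^i_t=-v^i_t\,\dd t-\beta\nabla\Phi_{\mu_t}(x^i_t)\,\dd t+\sqrt2\,\dd W^i_t ,
\end{equation}
where $\mu_t$ is the empirical measure of the positions. The empirical measure in phase space solves a Dean--Kawasaki equation of Vlasov--Fokker--Planck type~\cite{MRZ}.

\begin{corollary}\label{cor:inertia}
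Let $0<\mathfrak m\le\eps^{14}$, and let the initial velocities be centred Gaussian with covariance $\mathfrak m^{-1}I$, independent of the Brownian motions. Then Theorem~\ref{thm:main} holds for the positions in~\eqref{eq:inertia}.
\end{corollary}

This is a strongly damped regime. We do not treat mean free paths comparable to the range $\eps$.

\section{Proof of the main theorem}

We stop the particle system before the field becomes large. Up to that time we show that $u$ solves an approximation of~\eqref{eq:mildlimit}, with an error that is a positive power of $\eps$. The main step is the averaging of $S_2$ and $S_3$ in Section~\ref{sec:averaging}. Stability of~\eqref{eq:mildlimit} then gives the convergence, and also shows that the stopping does not occur.

Let $\kappa\in(0,1/10)$ be a small number, to be fixed in Section~\ref{sec:conclusion}. Put
\[
R=\eps^{-\kappa},\qquad\tau=T\wedge\inf\{t\ge0:\|\phi_t\|_\eps\ge R\},\qquad\tn f=\sup_{t\le\tau}\|f_t\|_\eps .
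\]
We say that an event holds \emph{with high probability} if its probability tends to one. By~\ref{A3} we have $\tau>0$ with high probability, and all pathwise estimates refer to this event. We write $Y\preceq Y'$ if $Y\le CR^pY'$, where $p$ is a numerical constant independent of $\kappa$, and $C$ is independent of $N$. Powers of $\log\frac1\eps$ are absorbed in this notation. In particular, $|b_\eps|\preceq1$.

\subsection{Linear estimates}

Let $\av\xi=(1+|\xi|^2)^{1/2}$ and $\Lambda=(1-\eps^2\Delta)^{1/2}$. By scaling, standard properties of Besov spaces give
\begin{equation}\label{eq:norms}
\begin{gathered}
\|f\|_\eps\le C\|\Lambda^{-4}f\|_\infty,\qquad\|\Lambda^{-5}f\|_\infty\le C\|f\|_\eps,\qquad\|\Lambda^j\cJ f\|_\infty\le C_j\|f\|_\eps,\\
\|hf\|_\eps\le C\|f\|_\eps\max_{j\le5}\eps^j\|\nabla^jh\|_\infty .
\end{gathered}
\end{equation}
Up to a factor $\log\frac1\eps$, the norm $\|f\|_\eps$ is equivalent to $\sup_\lambda\av{\eps\lambda}^{-4}\|\Delta_\lambda f\|_\infty$. We also use the following elementary fact.
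\begin{enumerate}[label=(M)]
\item\label{M} If $h$ is supported in $\{|\xi|\le2\lambda\}\subset\R^D$ and $|\partial^\gamma h|\le L\lambda^{-|\gamma|}$ for $|\gamma|\le D+1$, then $h$ is the Fourier transform of a function of $L^1$ norm at most $CL$.
\end{enumerate}

The operator $-\cA$ has the symbol $\omega_\eps(k)=\eps^{-4}\omega(\eps k)$, where $\omega(\xi)=|\xi|^2(1-\hat J(\xi)^2)$. By~\ref{A1},
\begin{equation}\label{eq:omega}
\omega(\xi)=|\xi|^4+O(|\xi|^6),\qquad\omega(\xi)\asymp|\xi|^4\av\xi^{-2},\qquad|\partial^\gamma\omega(\xi)|\le C_\gamma|\xi|^{-|\gamma|}\omega(\xi).
\end{equation}
Write $P_t=e^{t\cA}$ and $(\cI f)_t=\int_0^tP_{t-s}f_s\,\dd s$. From~\ref{M} and~\eqref{eq:omega} we get, for $t\le T$,
\begin{equation}\label{eq:block}
\|\Delta_\lambda P_tf\|_\infty\le C\exp\big(-ct\lambda^4\av{\eps\lambda}^{-2}\big)\|\Delta_\lambda f\|_\infty .
\end{equation}
On the block $\lambda$, the operators $\nabla^2$, $\cA$ and $1-\cJ$ have norms of order at most $\lambda^2$, $\lambda^4\av{\eps\lambda}^{-2}$ and $(\eps\lambda)^2\av{\eps\lambda}^{-2}$. Integrating~\eqref{eq:block} in time, we obtain
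\begin{equation}\label{eq:duhamel}
\tn{P_\cdot f_0}+\tn{\cI\cA f}+\tn{\cI\nabla^2f}+\eps^{-2}\tn{(1-\cJ)\cI\nabla^2f}\le C\log\tfrac1\eps\;\tn f .
\end{equation}

\begin{lemma}\label{lem:maximal}
Let $M$ be a continuous distribution-valued martingale. Suppose that, for a deterministic $L$ and all smooth $\varphi$,
\[
\dd[\av{M,\varphi}]_t\le L^2\|\Lambda^{-2}\nabla\varphi\|_2^2\,\dd t .
\]
Then $\E\sup_{t\le T}\|\int_0^tP_{t-s}\,\dd M_s\|_\infty\le C_\delta\,\eps^{-\delta}L$ for every $\delta>0$.
\end{lemma}

\begin{proof}
Denote the stochastic convolution by $Y(t,x)$, and let $\eta=|t-t'|+|x-x'|$. By Plancherel's theorem and~\eqref{eq:omega}, the increment $Y(t,x)-Y(t',x')$ is the terminal value of a martingale with quadratic variation at most
\[
CL^2\sum_{k\ne0}\frac{|k|^2\av{\eps k}^{-4}}{\omega_\eps(k)}\min(1,|k|^4\eta)\le CL^2\eta^{\delta/2}\sum_{k\ne0}|k|^{-2+2\delta}\av{\eps k}^{-2}\le CL^2\eps^{-2\delta}\eta^{\delta/2}
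\]
for small $\delta$. The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give the claim.
\end{proof}

For $t\le\tau$ we have $\|\rho_t\|_\eps\le C$. Since $\rho_t\ge0$, every ball of radius $\eps$ has mass at most $C\eps^d$. The Sobolev inequality on such balls gives
\begin{equation}\label{eq:mass}
\av{\rho_t,|\zeta|^2}\le C\|\Lambda^2\zeta\|_2^2 .
\end{equation}
Let $Z_t=\int_0^tP_{t-s}\nabla\cdot\dd Q_s$, so that
\begin{equation}\label{eq:mild}
\phi_t=P_t\phi_0+Z_t+(\cI\nabla^2:\Sigma)_t .
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\tn{S_2}+\tn{S_3}+\tn{\Sigma_4}\preceq1$ and $\tn{(1-\cJ)\cI\nabla^2:\Sigma}\preceq\eps$. For every $\delta>0$, with high probability $\tn Z+\tn{P_\cdot\phi_0}\le\eps^{-\delta}$.
\end{lemma}

\begin{proof}
For $t\le\tau$, \eqref{eq:norms} gives $\eps^j\|\nabla^ju\|_\infty\le C_jR$. In particular $|\eps u|\le\frac12$ for small $\eps$. On this range, $V_4$, $\tilde V_4$ and their derivatives are bounded by $C(1+|u|)^4$. The first claim follows from the product estimate in~\eqref{eq:norms}, and the second from~\eqref{eq:duhamel}. By~\eqref{eq:QV} and~\eqref{eq:mass}, Lemma~\ref{lem:maximal} applies to $\Lambda^{-4}\nabla\cdot Q_{\cdot\wedge\tau}$ with a constant $L$. This bounds $Z$. The bound on $P_t\phi_0$ follows from~\ref{A3} and~\eqref{eq:duhamel}.
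\end{proof}

\subsection{Averaging of the quadratic and cubic terms}
\label{sec:averaging}

A symbol $m$ is called \emph{tame} if for every $j\in\mathbb N$ there is a constant $C$ with the following property. For every small $\eps$ there is a complex measure $\nu$ on $(\T^d)^n$, of total variation at most $C(\log\frac1\eps)^C$, such that
\begin{equation}\label{eq:tame}
m(\eps k_1,\dots,\eps k_n)\prod_{i=1}^n\av{\eps k_i}^j=\hat\nu(k_1,\dots,k_n)\qquad\text{for all }k_i\in2\pi\Z^d .
\end{equation}
Matrix-valued symbols are treated componentwise. Symbols that are singular at the origin are set to zero there. The value at the origin plays no role, since it can be changed by adding a multiple of Lebesgue measure to $\nu$. A symbol $h$ has \emph{degree zero} if it is smooth away from the origin and $|\partial^\gamma h(\xi)|\le C_\gamma|\xi|^{-|\gamma|}\av\xi^{C_\gamma}$ for all $\gamma$.

\begin{lemma}\label{lem:tame}
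\begin{enumerate}[label=(\alph*)]
\item Schwartz functions are tame. The product of a tame symbol and a symbol of degree zero is tame.
\item If $m$ is a tame symbol in two variables and $r_q$ is as in~\eqref{eq:null} with $n=2$, then $m(\xi_1,\xi_2+\xi_3)\,r_q(\xi_2,\xi_3)$ is tame.
\item If $m$ is tame and $t\le\tau$, then
\[
\|m[\phi,\dots,\phi,f]\|_\infty\preceq\|f\|_\eps,\qquad\|m[\phi,\dots,\phi,f]\|_2\preceq\|\Lambda^{-2}f\|_2 .
\]
If $n=3$, then also $\|\int m[\phi,\delta_y,\delta_y]\,\phi(\dd y)\|_\infty\preceq\eps^{-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first statement follows by periodising the inverse Fourier transform. For the second, let $h$ have degree zero and decompose $h\prod_i\av{\xi_i}^{-j'}$ into dyadic pieces $|\xi|\sim\lambda$. Only pieces with $\lambda\gtrsim\eps$ meet the lattice. For large $j'$, fact~\ref{M} shows that each piece is the Fourier transform of a function of $L^1$ norm at most $C\av\lambda^{-1}$. These bounds sum to $C\log\frac1\eps$. It remains to convolve with the measure representing $m$ for the exponent $j+j'$.

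(b) The symbol $m(\xi_1,\xi_2+\xi_3)\av{\xi_1}^{j'}\av{\xi_2+\xi_3}^{j'}$ is represented by the image of $\nu$ under $(y_1,y_2)\mapsto(y_1,y_2,y_2)$. The remaining factor $\av{\xi_1}^{-j'}\av{\xi_2+\xi_3}^{-j'}r_q(\xi_2,\xi_3)$ decays like $\av\xi^{-j'}$, together with its derivatives. For large $j'$ it absorbs the weights in~\eqref{eq:tame} and still has an integrable inverse Fourier transform.

(c) With $j=10$ in~\eqref{eq:tame},
\[
m[f_1,\dots,f_n](x)=\int\prod_{i=1}^n(\Lambda^{-10}f_i)(x-y_i)\,\nu(\dd y).
\]
Together with~\eqref{eq:norms}, this gives the first two bounds. The kernel $K$ of $\Lambda^{-10}$ satisfies $\eps^i\|\nabla^iK\|_\infty\le C\eps^{-d}$ for $i\le5$. So~\eqref{eq:norms} yields $|\int K(x'-y)K(x''-y)\,\phi(\dd y)|\le C\eps^{-d}R$ for all $x',x''$, and the third bound follows.
\end{proof}

We say that a symbol $F$ has \emph{order two} if it is a finite sum of tame symbols multiplied by homogeneous quadratic polynomials. Put $\Omega(\xi)=\omega(\xi_1)+\dots+\omega(\xi_n)$. By~\eqref{eq:omega}, the quotient of a homogeneous quartic polynomial by $\Omega$ has degree zero. Lemma~\ref{lem:tame}(a) therefore shows:
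\begin{equation}\label{eq:key}
\begin{gathered}
\text{if $F$ has order two, then $qF/\Omega$ is tame}\\
\text{for every homogeneous quadratic polynomial $q$.}
\end{gathered}
\end{equation}
A derivative acting on an argument of a form, or on its value, multiplies the symbol by $\eps^{-1}$ times a linear function of $\xi$. Hence $\eps^4F/\Omega$, combined with any two derivatives, is $\eps^2$ times a tame symbol. In particular,
\begin{equation}\label{eq:slot}
\big\|\eps^4(F/\Omega)[\phi,\dots,\phi,\nabla^2:\Xi]\big\|_\infty\preceq\eps^2\|\Xi\|_\eps\qquad\text{for }t\le\tau .
\end{equation}

\begin{lemma}\label{lem:ito}
Let $n\in\{2,3\}$ and let $F$ be a matrix-valued symbol of order two that is symmetric in $\xi_1,\dots,\xi_n$. Put $H=-(\xi_{n-1}\cdot\xi_n)F/\Omega$ and
\[
D_F=n\eps^4(F/\Omega)[\phi,\dots,\phi,\nabla^2:\Sigma]+n(n-1)\eps^2\int H[\phi,\dots,\phi,\delta_y,\delta_y]\,\rho(\dd y).
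\]
Then, with high probability, $\tn{\cI\nabla^2:(F[\phi,\dots,\phi]-D_F)}\preceq\eps^2$.
\end{lemma}

\begin{proof}
Consider the corrector $Y=\eps^4(F/\Omega)[\phi,\dots,\phi]$. Its symbol decays rapidly, so $Y$ is a smooth function of $x$ and of the particle positions. We apply It\^o's formula, using~\eqref{eq:exact}. Since $\phi$ has mean zero, the term $\cA\phi$ contributes exactly $-F[\phi,\dots,\phi]$. By~\eqref{eq:QV}, the covariation of $\hat\phi(k)$ and $\hat\phi(l)$ has the density $-2(k\cdot l)\hat\rho(k+l)$. Therefore
\[
\dd Y=\big(D_F-F[\phi,\dots,\phi]\big)\dd t+\dd M,\qquad\dd M=n\eps^4(F/\Omega)[\phi,\dots,\phi,\nabla\cdot\dd Q].
\]
We apply $\nabla^2:$ and integrate against $P_{t-s}$. Two terms have to be estimated.

The first is
\[
\int_0^tP_{t-s}\,\dd(\nabla^2:Y_s)=\nabla^2:Y_t-P_t\nabla^2:Y_0+(\cI\cA\nabla^2:Y)_t .
\]
By~\eqref{eq:key} and Lemma~\ref{lem:tame}(c), $\tn{\nabla^2:Y}\preceq\eps^2$. By~\eqref{eq:duhamel}, this term is $\preceq\eps^2$.

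The second is the stochastic convolution of $\nabla^2:M$. Test this martingale with $\varphi$, and move one of the two outer derivatives onto $\varphi$. The other one and the divergence in front of $Q$ make~\eqref{eq:key} applicable. So $\av{\nabla^2:\dd M,\varphi}$ is a finite sum of terms
\[
\eps^2\av{\Lambda^{-2}\partial_i\varphi,\ m[\phi,\dots,\phi,\dd Q_j]},
\]
where $m$ is tame and includes the polynomial symbol of $\Lambda^2$. Each term has the form $\eps^2\av{\zeta,\dd Q_j}$. By duality, the $L^2$ bound in Lemma~\ref{lem:tame}(c) gives $\|\Lambda^2\zeta\|_2\preceq\|\Lambda^{-2}\nabla\varphi\|_2$. By~\eqref{eq:mass}, Lemma~\ref{lem:maximal} applies to $\nabla^2:M_{\cdot\wedge\tau}$ with $L\preceq\eps^2$. Taking $\delta<\kappa$ there completes the proof.
\end{proof}

We apply this lemma twice. The first application turns the quadratic term into a cubic and a linear one, and the second turns the cubic terms into a linear one.

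\begin{proposition}\label{prop:averaging}
There is a constant $\theta$, depending only on $J$ and equal to zero for $d=1$, such that with high probability
\[
\tn{\cI\nabla^2:\cJ(\eps^{-1}S_2+S_3)-\theta\,\cI\Delta\cJ^2u}\preceq\eps^{1/2}.
\]
\end{proposition}

\begin{proof}
For matrix-valued processes, write $f\equiv f'$ if $\tn{\cI\nabla^2:(f-f')}\preceq\eps^{1/2}$ with high probability. This holds if $\tn{f-f'}\preceq\eps^{1/2}$, by~\eqref{eq:duhamel}. It also holds if $f-f'$ is constant in space. The symbol of $\cJ S_n$ is
\[
\sigma_n(\xi)=\hat J(\xi_1+\dots+\xi_n)s_n(\xi).
\]
By~\eqref{eq:null}, it is a sum of Schwartz functions multiplied by homogeneous quadratic polynomials. So it has order two.

\emph{Step 1: the quadratic term.} Lemma~\ref{lem:ito} gives $\eps^{-1}\cJ S_2\equiv\eps^{-1}D_{\sigma_2}$. In the first part of $\eps^{-1}D_{\sigma_2}$ we may replace $\Sigma$ by $\eps^{-1}S_2$. Indeed, $\tn{\Sigma-\eps^{-1}S_2}\preceq1$, so the error is $\preceq\eps$ by~\eqref{eq:slot}. What remains is $F'[\phi,\phi,\phi]$, where
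\[
F'(\xi_1,\xi_2,\xi_3)=-2\,\frac{\sigma_2(\xi_1,\eta)}{\omega(\xi_1)+\omega(\eta)}\,\big((\eta\otimes\eta):s_2(\xi_2,\xi_3)\big),\qquad\eta=\xi_2+\xi_3 .
\]
By~\eqref{eq:key}, \eqref{eq:null} and Lemma~\ref{lem:tame}(b), the symbol $F'$ has order two.

In the second part of $\eps^{-1}D_{\sigma_2}$ we insert $\rho=1+\eps\phi$. The term $1$ gives a constant. The term $\eps\phi$ gives the Fourier multiplier
\[
\ell_2(k)=2\eps^2\sum_{l\in2\pi\Z^d}H_2(\eps l,\eps k-\eps l),\qquad H_2=-(\xi_1\cdot\xi_2)\,\sigma_2/\Omega,
\]
applied to $\phi$. Thus $\eps^{-1}\cJ S_2\equiv F'[\phi,\phi,\phi]+\ell_2\phi$.

\emph{Step 2: the cubic terms.} Let $F_3$ be the symmetrisation of $F'+\sigma_3$. It has order two, so $F_3[\phi,\phi,\phi]\equiv D_{F_3}$. The first part of $D_{F_3}$ is $\preceq\eps$, by~\eqref{eq:slot} and $\tn\Sigma\preceq\eps^{-1}$. In the second part, the term $\eps\phi$ of $\rho$ contributes $\preceq\eps^{3-d}\le\eps$, by~\eqref{eq:key} and Lemma~\ref{lem:tame}(c). The term $1$ gives the Fourier multiplier
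\[
\ell_3(k)=6\eps^2\sum_{l\in2\pi\Z^d}H_3(\eps k,\eps l,-\eps l),\qquad H_3=-(\xi_2\cdot\xi_3)\,F_3/\Omega,
\]
applied to $\phi$. Altogether, $\cJ(\eps^{-1}S_2+S_3)\equiv\ell\phi$, where
\[
\ell(k)=\eps^2\sum_lh(\eps k,\eps l),\qquad h(\xi,\zeta)=2H_2(\zeta,\xi-\zeta)+6H_3(\xi,\zeta,-\zeta),\qquad\xi,\zeta\in\R^d .
\]

\emph{Step 3: the multiplier.} The symbol $F'$ is symmetric in its last two arguments, and $F'(\xi,\zeta,-\zeta)=0$ because $\eta=0$. Hence
\[
F_3(\xi,\zeta,-\zeta)=\sigma_3(\xi,\zeta,-\zeta)+\tfrac13F'(\zeta,\xi,-\zeta)+\tfrac13F'(-\zeta,\xi,\zeta).
\]
The denominators in the last two terms are $\omega(\zeta)+\omega(\xi\mp\zeta)$. They vanish only at $(\xi,\zeta)=0$, and to fourth order. Counting orders of vanishing, we find that $h$ is smooth away from the origin of $\R^{2d}$ and that, for every $j$,
\[
|h(\xi,\zeta)|+|(\xi,\zeta)|\,|\nabla h(\xi,\zeta)|\le C_j\av{(\xi,\zeta)}^{-j}.
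\]
It follows that $|\ell(k)|\le C_j\eps^{2-d}\av{\eps k}^{-j}$. For $d=1$ we put $\theta=0$. For $d=2$ we define $\theta$ by
\begin{equation}\label{eq:theta}
\theta I=\frac1{(2\pi)^2}\int_{\R^2}h(0,\zeta)\,\dd\zeta .
\end{equation}
The right-hand side commutes with all orthogonal matrices, so it is indeed a multiple of $I$. For $d=2$ the bound $C|\zeta|^{-1}\av\zeta^{-3}$ on $\nabla h$ is integrable in $\zeta$. For $0<|k|\le1/\eps$, the Riemann sum $\ell(k)$ therefore differs from $(2\pi)^{-2}\int h(\eps k,\zeta)\,\dd\zeta$ by at most $C\eps$, and this integral differs from $\theta I$ by at most $C\eps|k|$. In both dimensions we conclude that
\[
|\ell(k)-\theta\hat J(\eps k)^3I|\le C(\eps|k|)^{1/2}\av{\eps k}^{-12}\qquad\text{for }k\ne0 .
\]
By~\eqref{eq:omega}, $e^{-s\omega_\eps(k)}\le Cs^{-15/16}|k|^{-15/4}\av{\eps k}^2$. The Cauchy--Schwarz inequality gives
\[
\|P_s\nabla^2:(\ell\phi-\theta\cJ^3\phi\,I)\|_\infty\le C\eps^{1/2}s^{-15/16}\Big(\sum_{k\ne0}|k|^{-5/2}\Big)^{1/2}\|\Lambda^{-10}\phi\|_2 .
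\]
The sum converges, the last factor is at most $CR$, and $s^{-15/16}$ is integrable. Thus $\ell\phi\equiv\theta\cJ^2u\,I$.
\end{proof}

\subsection{Replacement of the noise}
\label{sec:noise}

Let $\Pi$ be the orthogonal projection of $L^2(\T^d;\R^d)$ onto the frequencies $|k|\le R/\eps$. Define the symmetric operator $\Gamma_t$ on the range of $\Pi$ by $\av{\Gamma_t\zeta,\zeta}=\av{\rho_t,|\zeta|^2}$. For $\zeta$ in this range, $|\zeta|^2$ has frequencies at most $2R/\eps$. Hence, for $t\le\tau$,
\[
\|\Gamma_t-1\|\le C\eps R^4\|\phi_t\|_\eps\le C\eps R^5\le\tfrac12 .
\]
We define $B=B^N$ by
\[
\Pi\,\dd B_t=2^{-1/2}\,\Gamma_t^{-1/2}\,\Pi\,\dd Q_t\qquad\text{for }0\le t\le\tau .
\]
For all other times, and for the component $(1-\Pi)B$, we use the increments of an independent cylindrical Wiener process. By~\eqref{eq:QV} and L\'evy's theorem, $B$ is a cylindrical Wiener process. We set
\[
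X^\eps_t=\sqrt2\,\cJ\int_{-\infty}^tP_{t-s}\nabla\cdot\dd B_s .
\]
This is a stationary Gaussian field with $\E X^\eps_t(x)^2=c_\eps$.

\begin{proposition}\label{prop:closed}
Let $b_\eps=3gc_\eps+\theta+b$, and define $\cR$ by
\begin{equation}\label{eq:closed}
u_t=P_t(u_0-X^\eps_0)+X^\eps_t+\Big(\cI\Delta\cJ^2\big(g(u^3-3c_\eps u)-bu\big)\Big)_t+\cR_t .
\end{equation}
Then, with high probability, $\sup_{t\le\tau}\|\cR_t\|_{\C^{2\alpha}}\preceq\eps^{1/4-2\alpha}$.
\end{proposition}

\begin{proof}
Let $M=\cJ\nabla\cdot(Q-\sqrt2B)$, stopped at $\tau$. On $[0,\tau]$ we have
\[
\Pi(\dd Q-\sqrt2\,\dd B)=\sqrt2\,(\Gamma^{1/2}-1)\Pi\,\dd B .
\]
With $\zeta=\nabla\cJ\varphi$, and using~\eqref{eq:mass} for the high frequencies, we get
\[
\frac{\dd[\av{M,\varphi}]}{\dd t}\le C\|\Gamma-1\|^2\|\zeta\|_2^2+C\|\Lambda^2(1-\Pi)\zeta\|_2^2\preceq\eps^2\|\Lambda^{-2}\nabla\varphi\|_2^2 .
\]
The last step uses that $\hat J$ decays faster than any power and that $R$ is a negative power of $\eps$. By Lemma~\ref{lem:maximal}, $\tn{\cJ Z-X^\eps+P_\cdot X^\eps_0}\preceq\eps$ with high probability.

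Now apply $\cJ$ to~\eqref{eq:mild} and insert~\eqref{eq:Sigma}. The term $\eps\Sigma_4$ contributes $\preceq\eps$, by Lemma~\ref{lem:apriori} and~\eqref{eq:duhamel}. Together with Proposition~\ref{prop:averaging}, this gives $\tn\cR\preceq\eps^{1/2}$.

Each of the terms $u$, $P_tu_0$, $X^\eps_t-P_tX^\eps_0$ and $\cI\Delta\cJ^2(\cdots)$ in~\eqref{eq:closed} has the form $\cJ f$ with $\tn f\preceq1$. For the third we use Lemma~\ref{lem:maximal} again, applied to $\Lambda^{-2}\nabla\cdot B$. So $\cR_t(\eps\,\cdot)$ has norm $\preceq1$ in $B^6_{\infty,\infty}(\R^d)$ and norm $\preceq\eps^{1/2}$ in $B^{-4}_{\infty,\infty}(\R^d)$. By interpolation, its norm in $B^1_{\infty,\infty}(\R^d)$ is $\preceq\eps^{1/4}$. Undoing the scaling costs a factor $\eps^{-2\alpha}$ in $\C^{2\alpha}$.
\end{proof}

\subsection{The limit equation}

Write $X^{\eps,1}=X^\eps$, $X^{\eps,2}=(X^\eps)^2-c_\eps$ and $X^{\eps,3}=(X^\eps)^3-3c_\eps X^\eps$. Let $X$ be built from the same $B$. The joint law of these fields does not depend on how $B$ was constructed.

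\begin{lemma}\label{lem:wick}
For $j\le3$ and $\delta>0$, the process $X^{:j:}$ belongs to $C([0,T];\C^{-\delta})$ almost surely, and $\sup_{t\le T}\|X^{\eps,j}_t-X^{:j:}_t\|_{\C^{-\delta}}\to0$ in probability.
\end{lemma}

\begin{proof}
Let $Y$ be $X$ or $X^\eps$. The Fourier modes are Ornstein--Uhlenbeck processes, and~\eqref{eq:omega} gives, for $k\ne0$,
\begin{gather*}
\E|\hat Y_t(k)|^2\le C|k|^{-2},\qquad\E|\hat Y_t(k)-\hat Y_s(k)|^2\le C|k|^{-2}\min(1,|t-s||k|^4),\\
\E|\hat X^\eps_t(k)-\hat X_t(k)|^2\le C|k|^{-2}\min(1,\eps^2|k|^2).
\end{gather*}
By Wick's theorem, the Fourier covariances of the $j$-th Wick powers are $j$-fold convolutions of those of the fields. For $d\le2$ and small $\eta>0$, the convolution of $\av k^{-2+\eta}$ with at most two factors $\av k^{-2}$ is bounded by $C\av k^{-2+2\eta}$. Hence
\begin{align*}
\E|\Delta_\lambda(X^{\eps,j}_t-X^{:j:}_t)(x)|^2&\le C\eps^\eta\lambda^{2\eta},\\
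\E|\Delta_\lambda(Y^{:j:}_t-Y^{:j:}_s)(x)|^2&\le C|t-s|^{\eta/4}\lambda^{2\eta}.
\end{align*}
These variables lie in a fixed Wiener chaos, so all their moments obey the corresponding bounds. Interpolation between the two bounds, the Besov embedding and Kolmogorov's criterion give the claim.
\end{proof}

Global solutions of the two-dimensional equation were constructed in~\cite{RYZ} by an energy estimate in $H^{-1}$. We need bounds in stronger norms, and so we include a proof. It starts from the same estimate.

\begin{proposition}\label{prop:global}
Almost surely, Equation~\eqref{eq:CH} has a unique solution on every interval $[0,T]$. It does not depend on $\alpha$.
\end{proposition}

\begin{proof}
The product is continuous from $\C^{2\alpha}\times\C^{-\alpha}$ to $\C^{-\alpha}$, and $\Delta e^{-t\Delta^2}$ maps $\C^{-\alpha}$ to $\C^{2\alpha}$ with norm at most $Ct^{-3/4}$. Since $\frac34+6\alpha<1$, the contraction principle gives a unique maximal solution on an interval $[0,T_*)$. The integral in~\eqref{eq:mildlimit} is bounded in $\C^{2\alpha}$ near $t=0$, so $\psi$ is also the solution for every smaller $\alpha$. For $t>0$ it is continuous in $\C^{2-\delta}$ for all $\delta>0$. If $T_*<\infty$, then $\|\psi_t\|_{\C^{2\alpha}}$ is unbounded as $t\uparrow T_*$.

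Suppose that $T_*<\infty$. We take $d=2$, which contains the case $d=1$. Write
\[
\mathsf F(\psi)=g\psi^3+f,\qquad f=Y_2\psi^2+Y_1\psi+Y_0,
\]
where the $Y_j$ are bounded in every $\C^{-\delta}$. Let $0<t_0<T'<T_*$. Space-time norms refer to $[t_0,T']\times\T^2$, constants are independent of $T'$, and $\delta$ is small. We use the standard bounds
\begin{align}
\|Yh\|_{B^{-\delta}_{p,\infty}}&\le C\|Y\|_{\C^{-\delta}}\|h\|_{B^{2\delta}_{p,\infty}},\notag\\
\|\nabla^j\Delta e^{-s\Delta^2}h\|_q&\le Cs^{-\frac{2+j+\delta}4-\frac12(\frac1p-\frac1q)}\|h\|_{B^{-\delta}_{p,\infty}}\qquad(p\le q).\label{eq:heat}
\end{align}

\emph{Step 1.} Let $\mathcal D=1+\|\nabla\psi\|_2^2+\|\psi\|_4^4$. For $j\le3$ we have $\|\psi^j\|_1\le C\mathcal D^{3/4}$ and $\|\nabla\psi^j\|_1\le C\mathcal D$. By interpolation, $|\av{f,\psi}|\le C\mathcal D^{7/8}$. The field $\psi$ has mean zero, and testing the equation with $(-\Delta)^{-1}\psi$ gives
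\[
\tfrac12\tfrac{\dd}{\dd t}\|\psi\|_{\dot H^{-1}}^2+\|\nabla\psi\|_2^2+g\|\psi\|_4^4=-\av{f,\psi}.
\]
Hence $\|\psi\|_{L^2H^1}+\|\psi\|_{L^4}\le C$.

\emph{Step 2.} Let $\psi_1(t)=\int_{t_0}^t\Delta e^{-(t-s)\Delta^2}f_s\,\dd s$ and $\psi_2=\psi-\psi_1$. Then $(\partial_t+\Delta^2)\psi_2=g\Delta\psi^3$, and so
\[
\tfrac12\tfrac{\dd}{\dd t}\|\psi_2\|_2^2+\|\Delta\psi_2\|_2^2+\tfrac{3g}2\|\psi\nabla\psi\|_2^2\le\tfrac{3g}2\|\psi\nabla\psi_1\|_2^2 .
\]
Put $\mathcal E=1+\|\psi\nabla\psi_1\|_{L^2}^2$. The last inequality, Step~1 and the bound $\|h\|_6^6\le C\|h\|_2^4\|h\|_{H^2}^2$ give
\[
\|\psi_2\|_{L^6}^2+\|\psi^2\|_{L^2H^1}^2\le C\mathcal E .
\]
Since $\psi^2$ is bounded in $L^2$, interpolation gives $\|\psi^2\|^2_{L^2H^{1/3}}\le C\mathcal E^{1/3}$. The space $H^{1/3}$ embeds in $B^{1/12}_{8/3,\infty}$, so $\|f\|^2_{L^2B^{-\delta}_{8/3,\infty}}\le C\mathcal E^{1/3}$.

For $p=\frac83$ and $\delta=0$, the power of $1/s$ in~\eqref{eq:heat} is $\frac{29}{48}<\frac23$ if $(j,q)=(0,6)$, and $\frac{63}{80}<\frac45$ if $(j,q)=(1,\frac{10}3)$. For small $\delta$, Young's inequality in time therefore yields
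\[
\|\psi_1\|_{L^6}^2+\|\nabla\psi_1\|_{L^{10/3}}^2\le C\mathcal E^{1/3}.
\]
Finally, $\|\psi\|_{L^5}\le\|\psi\|_{L^4}^{2/5}\|\psi\|_{L^6}^{3/5}$. Thus
\[
\mathcal E\le1+\|\psi\|_{L^5}^2\|\nabla\psi_1\|^2_{L^{10/3}}\le C\mathcal E^{3/5+1/3}.
\]
The exponent is less than one, so $\mathcal E\le C$. In particular, $\|\psi\|_{L^6}+\|\psi^2\|_{L^2H^1}\le C$.

\emph{Step 3.} Now $f$ is bounded in $L^2B^{-\delta}_{10,\infty}$, and~\eqref{eq:heat} bounds $\psi_1$ in $L^{10}$. The operator $\Delta e^{-s\Delta^2}$ maps $L^{30/13}$ to $L^{10}$ with norm at most $Cs^{-2/3}$. By the Hardy--Littlewood--Sobolev inequality in time, on $[t_1,T']\times\T^2$ we have
\[
\|\psi_2\|_{L^{10}}\le C(t_1)+C\|\psi\|_{L^6}^2\|\psi\|_{L^{10}} .
\]
For $t_1$ close to $T_*$ the $L^6$ norm is small. Hence $\psi\in L^{10}([t_0,T_*)\times\T^2)$.

\emph{Step 4.} We have
\[
\|\mathsf F(\psi)\|_{B^{-\alpha}_{5,\infty}}\le C(1+\|\psi\|_{10}^2)(1+\|\psi\|_{\C^{2\alpha}}),
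\]
and $\Delta e^{-s\Delta^2}$ maps this space to $\C^{2\alpha}$ with norm at most $Cs^{-3/4}$. H\"older's inequality in time gives
\[
\|\psi_t\|^5_{\C^{2\alpha}}\le C+C\int_{t_0}^t(1+\|\psi_s\|_{10}^{10})(1+\|\psi_s\|^5_{\C^{2\alpha}})\,\dd s .
\]
By Gr\"onwall's lemma, $\|\psi_t\|_{\C^{2\alpha}}$ stays bounded as $t\uparrow T_*$. This is a contradiction.
\end{proof}

\subsection{Removal of the stopping time}
\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only finitely many estimates of the form $\preceq$ have been used, and their powers of $R$ do not depend on $\kappa$. We fix $\kappa$ so small that all these powers are at most $\eps^{-1/8}$. We then take $\alpha<\min(\kappa/2,\delta,1/30)$. By Proposition~\ref{prop:closed}, $\sup_{t\le\tau}\|\cR_t\|_{\C^{2\alpha}}\to0$ in probability. Below, $o(1)$ denotes quantities that tend to zero in probability.

Let $\bar\phi^N=X+\psi$ be the solution driven by $B^N$, and let $\psi^\eps=u-X^\eps$. By~\eqref{eq:closed},
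\[
\psi^\eps_t=P_t(u_0-X^\eps_0)+\int_0^t\Delta\cJ^2P_{t-s}\,\mathsf F^\eps_s(\psi^\eps_s)\,\dd s+\cR_t ,
\]
where $\mathsf F^\eps$ is defined like $\mathsf F$, with $X^{\eps,j}$ in place of $X^{:j:}$. We compare this with~\eqref{eq:mildlimit} in the norms
\[
\|f\|_{(t)}=\|f\|_{\C^{-\alpha}}+t^{2\alpha}\|f\|_{\C^{2\alpha}} .
\]

By~\eqref{eq:block} and $\lambda^4\av{\eps\lambda}^{-2}\ge c\lambda^2$, we have $\|P_tf\|_{(t)}\le C\|f\|_{\C^{-\alpha}}$ uniformly in $\eps$. Similarly, $\Delta\cJ^2P_s$ has norm at most $Cs^{-3/4}\lambda^{-1}$ on the block $\lambda$. The same bounds hold for the limit operators, and each Fourier mode converges uniformly on $[0,T]$. Consequently, uniformly in $s,t\le T$,
\begin{gather*}
\|P_t-e^{-t\Delta^2}\|_{\C^{-\alpha/2}\to\|\cdot\|_{(t)}}\to0,\qquad
s^{3/4}\|\Delta\cJ^2P_s-\Delta e^{-s\Delta^2}\|_{\C^{-\alpha}\to\C^{2\alpha}}\to0 .
\end{gather*}
By~\ref{A3} and Lemma~\ref{lem:wick}, the difference of the two initial terms is $o(1)$ in $\sup_{t\le T}\|\cdot\|_{(t)}$.

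The laws of $\sup_{t\le T}\|\psi_t\|_{(t)}$ and $\sup_{t\le T}\|X^{:j:}_t\|_{\C^{-\alpha}}$ do not depend on $N$. Outside an event of arbitrarily small probability we may therefore bound these quantities by a constant. The function $D(t)=\|\psi^\eps_t-\psi_t\|_{(t)}$ is continuous. As long as $t\le\tau$ and $D\le1$, Lemma~\ref{lem:wick} and the product estimate give
\[
D(t)\le o(1)+C\int_0^t(t-s)^{-3/4}s^{-6\alpha}D(s)\,\dd s .
\]
Since $\frac34+6\alpha<1$, the kernel is bounded in $L^p(0,t)$ for some $p>1$, uniformly in $t\le T$. H\"older's inequality and Gr\"onwall's lemma give $\sup_{t\le\tau}D(t)=o(1)$. With Lemma~\ref{lem:wick},
\begin{equation}\label{eq:conv}
\sup_{t\le\tau}\|u_t-\bar\phi^N_t\|_{\C^{-\alpha}}=o(1).
\end{equation}

It remains to show that $\tau=T$. By~\eqref{eq:mild},
\[
\phi=u+(1-\cJ)\big(P_\cdot\phi_0+Z+\cI\nabla^2:\Sigma\big).
\]
We have $\|u\|_\eps\le C\eps^{-\alpha}\|u\|_{\C^{-\alpha}}$. So~\eqref{eq:conv} and Lemma~\ref{lem:apriori} give $\tn\phi\le\eps^{-2\alpha}<R$ with high probability. As $t\mapsto\|\phi_t\|_\eps$ is continuous, $\tau=T$ on this event. Finally,
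\[
\|\phi_t-u_t\|_{\C^{-4}}\le C\eps^2\|\phi_t\|_\eps\le C\eps^2R\qquad\text{for }t\le\tau .
\]
Together with~\eqref{eq:conv}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inertia}]
The variables $y^i=x^i+\mathfrak mv^i$ satisfy
\[
\dd y^i=-\beta\nabla\Phi_\mu(x^i)\,\dd t+\sqrt2\,\dd W^i .
\]
Define $\tilde\rho$ and $\tilde\phi$ from the $y^i$ as in~\eqref{eq:scaling}. Define $\tau$ with $\tilde\phi$, and stop also when $\max_i|x^i-y^i|$ reaches $\eps^6$. Up to this time, balls of radius $\eps$ have $\tilde\rho$-mass at most $C\eps^d$. Therefore
\[
\|\rho-\tilde\rho\|_\eps\le C\eps^5,\qquad|\nabla\Phi_\rho|\le C\eps^{-1},\qquad|\nabla\Phi_\rho(x^i)-\nabla\Phi_{\tilde\rho}(y^i)|\le C\eps^4 .
\]
The first bound holds at time zero with high probability, so $\tilde\phi_0$ satisfies~\ref{A3}.

The field $\tilde\phi$ solves~\eqref{eq:rescaled} with an additional drift $\nabla\cdot j$, where $|j|\le C\eps\tilde\rho$. We write $\nabla\cdot j=\nabla^2:\nabla\Delta^{-1}j$. The kernel of $\nabla\Delta^{-1}$ is integrable, so $\|\nabla\Delta^{-1}j\|_\eps\le C\eps$. This term can be included in $\eps\Sigma_4$, of which we used only the bound in Lemma~\ref{lem:apriori}. The proof of the theorem thus applies to $\tilde\phi$ up to the stopping time.

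Up to that time, $\mathfrak mv^i$ differs by $O(\mathfrak m/\eps)$ from a stationary Ornstein--Uhlenbeck process with variance $\mathfrak m$ and relaxation time $\mathfrak m$. With high probability, the maximum of these $N$ processes over $[0,T\eps^{-2}]$ is at most $C(\mathfrak m\log(N/\mathfrak m))^{1/2}=o(\eps^6)$. So the additional stopping does not occur. Since $\|\phi-\tilde\phi\|_\eps\le C\eps^4$, the conclusion carries over to $\phi$.
\end{proof}

\end{document}
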